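\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\def\R{\mathbb R}
\def\Z{\mathcal Z}
\def\M{\mathbf M}
\def\F{\mathbf F}
\def\Flat{\mathcal F}
\def\HH{\mathcal H}
\def\B{\mathcal B}
\def\U{\mathcal U}
\def\W{\mathcal W}
\def\E{\mathcal E}
\def\I{\mathcal I}
\def\LL{\mathbf L}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title[Min-max in arbitrary codimension]{Regularity of min-max minimal submanifolds in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove regularity and multiplicity one theorems for the min-max theory of $k$-dimensional minimal submanifolds in arbitrary codimension, with or without a fixed boundary. Let $k\geq 4$. For a $C^2$-generic metric, a dense subset of the mod $2$ min-max values, including all isolated ones, consists of volumes of multiplicity one minimal submanifolds whose interior singular set has codimension at least two. For every metric, the mountain pass value between two strictly stable submanifolds is attained either by such a submanifold or by a stable varifold.
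\end{abstract}
\maketitle

\section{Introduction}

Min-max methods produce a minimal variety whenever the space of cycles, or of chains spanning a given boundary, has sublevel sets with nontrivial topology. This paper studies the regularity of that variety in codimension larger than one.

Almgren \cite{alm2} obtained stationary integral varifolds in every dimension and codimension. For hypersurfaces, their regularity is due to Pitts \cite{pitts} and Schoen and Simon \cite{SS}. Generic multiplicity one in low dimensions is due to Zhou \cite{zhou}, after Chodosh and Mantoulidis \cite{CM}. De Lellis and Ramic \cite{dl-r} and Montezuma \cite{mon} extended the mountain pass theorem of Morse and Tompkins \cite{MT} and Shiffman \cite{Sh} to hypersurfaces with fixed boundary; see also \cite{MMN}.

Much less is known in higher codimension. Area minimizers are smooth outside a set of codimension two \cite{fed,alm3}, and the same has been conjectured for min-max varifolds; see the introduction of \cite{CZ}. Parametric methods apply to surfaces \cite{SU,PR}, but they have no counterpart in higher dimensions. According to the recent preprints \cite{OA1,OA2}, the singular set of any stationary integral varifold in Euclidean space has codimension at least one. Triple junctions show that stationarity alone gives no more.

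We fix the following setting. Let $(M^n,g)$ be a compact connected smooth Riemannian manifold, and let $2\leq q<k<n$ be integers. Let $\gamma^{k-1}$ be a closed embedded smooth submanifold of the interior of $M$. Both $\partial M$ and $\gamma$ may be empty. Let $\Z$ be a homology class of flat $k$-chains mod $2$ of finite mass with boundary $\gamma$.

A \emph{weight} is a positive function $w\in C^q(M)$ such that $\partial M$ is strictly convex in the metric $w^{2/k}g$. The weights form an open set $\W^q\subset C^q(M)$. The volume of $T\in\Z$ in that metric is $\M_w(T)=\int w\,d\|T\|$.

We call $T\in\Z$ an \emph{almost regular minimal submanifold} if it is supported in the interior of $M$, its multiplicity one varifold $|T|$ is stationary for $\M_w$ under variations fixing $\gamma$, and $\spt T\setminus\gamma$ is an embedded $C^2$ submanifold outside a relatively closed set $sing(T)$ with
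\[
\dim_{\HH} sing(T)\leq\max\{k-2,q\}.
\]
The regular part is smooth if $w$ is smooth. The main case is $q\leq k-2$, for instance $q=2$ and $k\geq4$, in which the singular set has codimension at least two.

We define min-max values by discrete families. Let $R_w(c,\delta)$ be the simplicial complex whose simplices are the finite subsets of $\{T\in\Z:\M_w(T)<c\}$ of diameter less than $\delta$ in the flat distance. Put
\[
H^w_d(c,c';\delta)=H_d\big(R_w(c,\delta),R_w(c',\delta);\mathbb Z_2\big).
\]
An open interval $I\subset(0,\infty)$ is \emph{$d$-essential} for $w$ if there are $a_0<a<b_0<b$ in $I$ and $\delta_0>0$ such that
\begin{equation}\label{essential}
H^w_d(b_0,a_0;\delta)\rightarrow H^w_d(b,a;\delta_0)\ \text{ is nonzero for every }\delta\leq\delta_0 .
\end{equation}
The \emph{min-max spectrum} $\Lambda(w)$ is the set of $c>0$ such that every interval around $c$ is essential in some degree. It contains the mountain pass values. For closed $M$ it contains the discrete versions of the widths of Almgren, Gromov and Guth, and it is unbounded (Proposition \ref{widths}).

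\begin{thm}\label{thmA}
For each open interval $I\subset(0,\infty)$, the following holds on an open and dense subset of $\W^q$: if $I$ meets $\Lambda(w)$, then some element of $I\cap\Lambda(w)$ is the volume of an almost regular minimal submanifold in $\Z$. The same holds on a $C^q$-open and dense set of smooth metrics with strictly convex boundary.

Consequently, for a residual set of $w\in\W^q$, a dense subset of $\Lambda(w)$, and so every isolated point of $\Lambda(w)$, is attained by almost regular minimal submanifolds.
\end{thm}

For one-parameter families we obtain a statement valid in every metric. Taking $M$ to be a large ball, it applies to an arbitrary boundary $\gamma\subset\R^n$.

\begin{thm}\label{thmB}
Let $w\in\W^q$. Let $\Gamma_1\neq\Gamma_2$ in $\Z$ be compact, embedded, strictly stable $C^2$ minimal submanifolds of the interior of $M$ with boundary $\gamma$. Let $c_*$ be the infimum of $\sup_t\M_w(T_t)$ over flat continuous paths in $\Z$ from $\Gamma_1$ to $\Gamma_2$. Then $\max_i\M_w(\Gamma_i)<c_*<\infty$, and at least one of the following holds:
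\begin{enumerate}
\item[(i)] $c_*$ is the volume of an almost regular minimal submanifold in $\Z$;
\item[(ii)] $c_*$ is the volume of a stable stationary integral varifold $V=\lim|T_j|$, where $T_j\in\Z$ is an almost regular local minimizer of $\M_{w_j}$ and $w_j\rightarrow w$ in $C^q$.
\end{enumerate}
For a residual set of $w$ one can take $w_j=w$ in {\rm (ii)}. For these $w$, therefore, $\gamma$ bounds a third almost regular minimal submanifold, of larger volume than $\Gamma_1$ and $\Gamma_2$.
\end{thm}

The limits of these statements are the following. Genericity is in $C^q$ with $q<k$, not in $C^\infty$. For $k=3$ we obtain multiplicity one, but only the bound $\dim_{\HH} sing(T)\leq2$. Theorem \ref{thmA} does not assert that every accumulation point of the spectrum is attained. We do not discuss regularity at points of $\gamma$.

Both theorems come from a min-max theorem with an explicit hypothesis.

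\begin{thm}\label{thmC}
Suppose that $I$ is $d$-essential for $w\in\W^q$. Suppose that there is a $C^q$-neighborhood of $w$ in which $I$ is not $j$-essential for any weight and any $j<d$. Then some element of $I\cap\Lambda(w)$ is the $w$-volume of an almost regular minimal submanifold in $\Z$.
\end{thm}

The theory for hypersurfaces relies on curvature estimates for stable solutions, which are not available here. We use a different mechanism. The absence of homology in lower degrees allows us to localize the min-max class at a single stationary varifold $V$: the min-max value does not change if a multiple of $\dist(\cdot,\spt\|V\|)^q$ is added to the weight. Thus a slice at distance $h$ from $V$ lies below the critical level by about $h^q$. A surgery at scale $h$ costs only $h^k\ll h^q$. This comparison is inspired by the catenoid estimate of Ketover, Marques and Neves \cite{KMN}, which concerns two sheets over a smooth unstable hypersurface. Here no smoothness of $V$ is known in advance. We combine the comparison with a quantitative form of Pitts' combinatorial argument, and show that $V$ is close to an area minimizer in all but roughly $r^{-q}$ balls of radius $r$. Hence its tangent cones are minimizing outside a set of dimension $q$.

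\subsection*{Organization}
Section \ref{s-def} contains the notation and the definition of sweepouts. Sections \ref{s-int} and \ref{s-tight} contain the interpolation and tightening constructions. The localization is proved in Section \ref{s-loc}, and the almost minimizing slices are found in Section \ref{s-am}. Theorem \ref{thmC} is proved in Section \ref{s-reg}, and the other two theorems in Section \ref{s-main}.

\section{Notation and min-max definitions}\label{s-def}

\subsection{Chains and varifolds}
We refer to \cite{fle} for chains mod $2$ and to \cite{al1,simon} for varifolds. A chain of finite mass is a rectifiable set with multiplicity one. On $\Z$ we use the flat distance
\[
\Flat(S,T)=\inf\{\M(Q):\partial Q=S+T\}.
\]
The functional $\M_u$ is defined on chains and varifolds for every positive continuous $u$. The sets $\{\M_u\leq c\}\subset\Z$ are compact. We write $\F$ for the usual metric on varifolds, dual to Lipschitz functions, and $\F(S,T)=\Flat(S,T)+\F(|S|,|T|)$. Distances and norms refer to $g$. Mollifications and blow-ups are taken in normal coordinates.

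Put $\B=\gamma\cup\partial M$. A vector field is \emph{admissible} if it vanishes on $\B$. For $u\in C^1$, let
\[
\delta_uV(Y)=\int\big(u\dv_PY+\langle\nabla u,Y\rangle\big)\,dV(x,P).
\]
We call $V$ \emph{stationary} for $u$ if this vanishes for all smooth admissible $Y$. Then $V$ has bounded generalized mean curvature in $M\setminus\B$. The monotonicity formula and Allard's rectifiability, integral compactness and regularity theorems apply there. Moreover,
\begin{equation}\label{nomass}
\|V\|(\gamma)=0 .
\end{equation}
To see this, test with $\zeta(t/\sigma)\,t\nabla t$, where $t=\dist(\cdot,\gamma)$ and $\zeta$ is a cutoff, and let $\sigma\rightarrow0$. The tangential divergence is bounded and tends to zero off $\gamma$. On $\gamma$ it is at least $1$, because $\dim\gamma<k$.

If $W$ and $W'$ are stationary integral varifolds with $\|W'\|\leq\|W\|$, then their tangent planes agree $\|W'\|$-almost everywhere. Hence $W-W'$ is a stationary integral varifold.

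\subsection{Sweepouts}

\begin{lemma}\label{open}
{\rm (a)} The condition that $I$ is $d$-essential is open under $C^0$ perturbations of $w$ and $g$.

{\rm (b)} Let $\U$ be a $C^0$-compact set of positive functions, for none of which $I$ is $j$-essential. Given a compact $J\subset I$ and $\eta,\delta'>0$, there is $\delta\in(0,\delta']$ such that
\[
H^u_j(c,c';\delta)\rightarrow H^u_j(c+\eta,c'+\eta;\delta')
\]
vanishes for all $u\in\U$ and all $c'\leq c$ in $J$.
\end{lemma}

\begin{proof}
For $\eta$ small and $u$ near $w$, the map \eqref{essential} factors through $H^u_d(b_0+\eta,a_0+\eta;\delta)\rightarrow H^u_d(b-\eta,a-\eta;\delta_0)$. A change of $g$ is treated in the same way, since it changes $\Flat$ by a bounded factor. This proves (a).

In (b) we may assume that $\eta$ is small. If the claim fails, there are nonzero maps with $u_i\rightarrow u$, $c_i\rightarrow c$, $c_i'\rightarrow c'$ and $\delta_i\rightarrow0$. Necessarily $c\geq c'+\eta$. For large $i$ these maps factor through
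\[
H^u_j(c+\eta/3,c'+\eta/3;\delta_i)\rightarrow H^u_j(c+2\eta/3,c'+2\eta/3;\delta').
\]
So $I$ is $j$-essential for $u$, a contradiction.
\end{proof}

Let $X$ be a finite simplicial complex which is a union of $d$-simplices. Let $[X]$ be their sum mod $2$, and $\partial X$ the support of $\partial[X]$. A \emph{$\delta$-fine family} is a map $\Phi:X\rightarrow\Z$, not necessarily continuous, such that every point has a neighborhood whose image has $\Flat$-diameter less than $\delta$. Fineness for $\F$ is defined in the same way.

Fix $a_0<a<b$ in $I$, $\delta_0>0$, and a linear map $\xi:H^w_d(b,a;\delta_0)\rightarrow\mathbb Z_2$. Suppose that $\Phi$ is $\delta_0$-fine, with $\M_w(\Phi)<b$ on $X$ and $\M_w(\Phi)<a$ on $\partial X$. Its restriction to the vertices of a fine subdivision defines a relative cycle, and hence a number $\xi(\Phi)$. This number is invariant under $\delta_0$-fine homotopies which respect the two bounds. In particular, it agrees on two such families that are $\delta_0/3$-fine and pointwise $\delta_0/3$-close. Conversely, a relative cycle of $(R_w(c,\delta),R_w(c',\delta))$ gives a $2\delta$-fine family: send each open simplex to one of its vertices.

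\begin{defi}
A \emph{sweepout} is a sequence of families $\Phi_j:X_j\rightarrow\Z$ whose fineness tends to zero, with $\xi(\Phi_j)=1$ and
\[
L(\{\Phi_j\}):=\limsup_j\,\sup_{X_j}\M_w(\Phi_j)<b,\qquad \limsup_j\,\sup_{\partial X_j}\M_w(\Phi_j)<a .
\]
If sweepouts exist, we let $\LL=\LL(\xi)$ be the infimum of $L(\{\Phi_j\})$.
\end{defi}

\begin{lemma}\label{xi}
If \eqref{essential} holds, then some $\xi$ admits sweepouts. Whenever $\xi$ admits sweepouts, $\LL\in[a,b)\cap\Lambda(w)$.
\end{lemma}

\begin{proof}
By total boundedness, there is a map of $\{\M_w<b_0\}$ into a finite subset of itself which moves points by less than $\delta$ and preserves $\{\M_w<a_0\}$. For $3\delta\leq\delta_0$ it is contiguous to the inclusion. So the image of \eqref{essential} is finite dimensional. These images decrease with $\delta$, and thus have a common nonzero element. Take $\xi$ equal to $1$ on it.

Clearly $a\leq\LL<b$. Given an interval around $\LL$, choose $a_0'<a'<\LL<b_0'<b'<b$ in it, and a sweepout which lies below $b_0'$ with boundary below $a_0'$. If the interval were not $d$-essential, the terms of this sweepout would be homologous, with the same boundary, to arbitrarily fine chains below $a'$. This contradicts the definition of $\LL$.
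\end{proof}

Until the end of Section \ref{s-reg} we assume the second hypothesis of Theorem \ref{thmC}, and fix any $\xi$ which admits sweepouts. \emph{We prove that $\LL(\xi)$ is the volume of an almost regular minimal submanifold.} By Lemma \ref{xi}, this implies Theorem \ref{thmC}.

Let $\U$ be the $C^0$-closure of a small $C^q$-ball around $w$. It is compact in $C^1$ and bounded in $C^{1,1}$. By Lemma \ref{open}(a), $I$ is not $j$-essential for any $u\in\U$ and $j<d$.

\section{Interpolation}\label{s-int}

In this section we pass from families that are fine for $\Flat$ to families that are fine for $\F$.

\begin{lemma}\label{glue}
Suppose that $T_i^j\rightarrow T$ in $\Z$ and $|T^j_i|\rightarrow V_i$ as $j\rightarrow\infty$, for $i=0,\dots,l$.
\begin{enumerate}
\item[(a)] Let $A_1,\dots,A_l$ be disjoint open sets, and $A_0$ the complement of their union. There are $T^j\rightarrow T$ with $|T^j|\rightarrow\sum_iV_i\llcorner A_i$. For $i\geq1$, $T^j$ agrees with $T_i^j$ on any given compact subset of $A_i$ when $j$ is large.
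\item[(b)] Every convex combination of the $V_i$ is a limit of $|T^j|$ for some sequence $T^j\rightarrow T$ in $\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $T^j_i+T^j_0=\partial Q^j_i$ with $\M(Q^j_i)\rightarrow0$. Let $\sigma_j\rightarrow0$ slowly. Choose $t_j\in(\sigma_j,2\sigma_j)$ so that the slices of $Q_i^j$ by $\dist(\cdot,M\setminus A_i)$ at $t_j$ have mass tending to zero. Take
\[
T^j=T_0^j+\sum_{i\geq1}\partial\big(Q_i^j\llcorner\{\dist(\cdot,M\setminus A_i)>t_j\}\big).
\]

(b) Let $\mathcal C$ be the closed set of all limits of $|T^j|$ with $T^j\rightarrow T$. It contains $|T|$, which has no atoms. By (a), we can replace $V_i$ by $|T|$ in small balls around finitely many atoms of $\|V_i\|$. Passing to the limit, the varifold $V_i'$ obtained by deleting all atoms belongs to $\mathcal C$.

Let $\lambda_i\geq0$ have sum one. Partition $M$, up to a set which is null for every $V_i'$, into small open cells. Assign to each cell, independently, the varifold $V_i'$ with probability $\lambda_i$. By (a) the outcome lies in $\mathcal C$. Its expectation is $\sum\lambda_iV_i'$, and its variance on any test function tends to zero with the mesh. So $\sum\lambda_iV_i'\in\mathcal C$.

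Finally, $\mathcal C$ is stable under the addition of an arbitrary varifold, which restores the atoms. Indeed, the boundary of a box $[0,\alpha]^k\times[0,\beta]$ with $\beta\ll\alpha\ll1$ is close to $2\alpha^k$ times a Dirac mass, and it bounds volume $\alpha^k\beta$. Sums of such boundaries approximate any varifold and have small fillings. In general position they do not cancel with $T^j$.
\end{proof}

\begin{prop}\label{interp}
For every $\kappa>0$ there is $\delta>0$ with the following property. If $\Phi:X\rightarrow\{\M_w<b\}$ is $\delta$-fine, there is $\Psi:X\rightarrow\Z$, $\kappa$-fine for $\F$, with $\Flat(\Phi(x),\Psi(x))<\kappa$. Each $|\Psi(x)|$ is within $\kappa$ of a convex combination of varifolds $|\Phi(y)|$, where $y\in\partial X$ if $x\in\partial X$.
\end{prop}

\begin{proof}
Subdivide $X$ so that simplices have images of diameter less than $\delta$. Extend $v\mapsto|\Phi(v)|$ linearly from the vertices to a continuous map $W$ into varifolds. By Lemma \ref{glue}(b) and compactness, if $\delta$ is small then for each $x$ there is $\Psi(x)$ with $\Flat(\Psi(x),\Phi(x))+\F(|\Psi(x)|,W(x))<\kappa/3$.
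\end{proof}

\section{Quantitative pull-tight}\label{s-tight}

We need a version of Almgren's tightening in which the first variation of a slice is controlled by its distance to the top level. For $0<s<1$ and $u\in\U$, put $\|Y\|_s=\|Y\|_{C^1}+s\|Y\|_{C^2}$ and
\[
G_{u,s}(V)=\sup\Big\{\frac{\delta_uV(Y)^2}{\|V\|(\spt Y)}:\ Y\text{ admissible},\ \|Y\|_s\leq1\Big\},
\]
with $0/0=0$. We apply such notation to a chain $S$ through $|S|$.

There is $c_0>0$ such that $f_Y(x)=\exp_xY(x)$ is a diffeomorphism of $M$ fixing $\B$ whenever $Y$ is admissible and $\|Y\|_{C^1}\leq c_0$. We have $\M_u(f_{Y\#}V)=\int\mathcal L(x,P,Y,\nabla Y)\,dV$, where $\mathcal L$ is uniformly $C^{1,1}$ in its last two variables. Therefore
\begin{equation}\label{taylor}
\M_u(f_{Y\#}V)\leq\M_u(V)+\delta_uV(Y)+C_0\E_V(Y),
\end{equation}
where $\E_V(Y)=\int(|Y|^2+|\nabla Y|^2)\,d\|V\|$. Suppose that $\|Y\|_{C^1}\leq1$ and $m=\|V\|(\spt Y)>0$. Since $|\delta_uV(Y)|\leq Cm$, the number $t=-c\,\delta_uV(Y)/m$ is small when $c>0$ is a small constant, and
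\begin{equation}\label{gain}
\delta_uV(tY)+2C_0\E_V(tY)\leq-\frac c2\,\frac{\delta_uV(Y)^2}{m}.
\end{equation}

\begin{prop}\label{tight}
There are $c_1>0$ and a compact set $M_0\subset M\setminus\partial M$ with the following property. Given $u\in\U$ with $u\geq w$, and small $s,\kappa>0$, there is $\delta>0$ such that the following holds. Let $\Phi$ be $\delta$-fine, with $\M_u(\Phi)\leq b_1<b-\kappa$ on $X$ and $\M_u(\Phi)\leq a_1<a-\kappa$ on $\partial X$. Then there is a family $\Psi$ of chains supported in $M_0$, $\kappa$-fine for $\F$, with $\xi(\Psi)=\xi(\Phi)$ and
\[
\M_u(\Psi)+c_1G_{u,s}(\Psi)\leq
\begin{cases}b_1+\kappa&\text{on }X,\\ a_1+\kappa&\text{on }\partial X.\end{cases}
\]
\end{prop}

\begin{proof}
By Proposition \ref{interp}, at the cost of $\kappa/2$ in the mass bounds we may assume that $\Phi$ is as fine for $\F$ as we wish.

If $\partial M\neq\varnothing$, let $t=\dist(\cdot,\partial M)$ and $Y_0=(t_0-t)_+^3\nabla t$. Strict convexity gives $u\tr_P\nabla^2t+\langle\nabla u,\nabla t\rangle\leq-c+C|\nabla^Pt|$ near $\partial M$. Hence, for small $t_0$, the integrand of $\delta_uV(Y_0)$ is negative on $\{t<t_0\}$. Flowing along $Y_0$ for unit time fixes $\gamma$, does not increase $\M_u$, and moves all chains into a fixed compact subset of the interior. Their images under the maps $f_Z$ below stay in a fixed compact subset $M_0$ of the interior.

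Consider
\[
e(V)=\sup\{-\delta_uV(Z)-2C_0\E_V(Z):\ Z\text{ admissible},\ \|Z\|_s\leq c_0\}.
\]
The fields $Z$ form a convex set which is precompact in $C^1$, so $e$ is continuous on varifolds of bounded mass. The expression in braces is concave in $Z$. A finite partition of unity thus gives a continuous map $V\mapsto Z_V$ attaining $e(V)$ up to $\kappa/2$. Write $Z=Z_V$ and $V'=f_{Z\#}V$. By \eqref{taylor},
\begin{equation}\label{drop}
\M_u(V')+e(V)+C_0\E_V(Z)\leq\M_u(V)+\kappa/2 ,
\end{equation}
and $\M_u(f_{tZ\#}V)\leq\M_u(V)+\kappa/2$ for $0\leq t\leq1$.

Let $Y$ be admissible with $\|Y\|_s\leq1$, and put $Y'(x)=(d\exp_x)_{Z(x)}^{-1}Y(f_Z(x))$. Then $Y'$ is admissible, $\|Y'\|_s\leq C$, and $m=\|V\|(\spt Y')\leq C\|V'\|(\spt Y)$. We have
\[
\delta_uV'(Y)=\frac{d}{dt}\Big|_{t=0}\M_u\big((f_{Z+tY'})_\#V\big).
\]
Since the derivative of $\mathcal L$ is Lipschitz, this differs from $\delta_uV(Y')$ by at most $C(\E_V(Z)m)^{1/2}$. By \eqref{gain}, $\delta_uV(Y')^2\leq Ce(V)m$. Hence $G_{u,s}(V')\leq C(e(V)+\E_V(Z))$, with $C$ independent of $s$ and $\kappa$.

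Let $\Psi(x)=f_{Z\#}\Phi(x)$ with $Z=Z_{|\Phi(x)|}$. The required inequality follows from \eqref{drop}. The deformation by $f_{tZ}$ is uniformly continuous for $\F$ on chains of bounded mass. So $\Psi$ is $\kappa$-fine and $\xi(\Psi)=\xi(\Phi)$.
\end{proof}

\section{Localization of the min-max class}\label{s-loc}

\subsection{The low density part of a chain}
We first bound the mass of the thin parts of a chain by its first variation. Only control against $C^1$ fields is available, so the monotonicity formula does not suffice. The next lemma replaces it. Its proof uses coordinate projections and the transport proof of the isoperimetric inequality. Related estimates on thin sets appear in \cite{DP,DGPR}.

\begin{lemma}\label{collapse}
Let $E\subset\R^n$ be a bounded $k$-rectifiable set with $\HH^k(E)=m<\infty$. There is a $1$-Lipschitz map $F:\R^n\rightarrow\R^n$ with $|F-\id|\leq C(n)m^{1/k}$ whose tangential Jacobian $J_EF$ vanishes almost everywhere on $E$.
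\end{lemma}

\begin{proof}
Let $A(F)=\int_EJ_EF\,d\HH^k$. Minimize $A(F)^{1/k}+c\sup|F-\id|$ over $1$-Lipschitz maps, where $c=c(n)$ is small. A minimizer exists, because $A$ is lower semicontinuous by the weak continuity of minors. It satisfies $|F-\id|\leq m^{1/k}/c$. Suppose that $A=A(F)>0$. The integer rectifiable varifold $W=F_\#|E|$ has mass $A$.

For each coordinate $k$-plane $P$, let $E_P\subset P$ be the projection of a bounded rectifiable set of measure at most $A$ carrying $W$. By the theorems of Brenier and McCann \cite{Br,McC}, there is a convex function $v_P$ on $P$ with $|Dv_P|\leq CA^{1/k}$ and $\det D^2v_P=1$ almost everywhere on $E_P$. Its gradient transports $E_P$ to the centered ball of equal volume. In particular, $\Delta v_P\geq k\,1_{E_P}$ as measures. Mollify, and put $Z^\epsilon=\sum_PD(v_P^\epsilon\circ\pi_P)$. This field is Lipschitz, $DZ^\epsilon\geq0$, and $|Z^\epsilon|\leq CA^{1/k}$.

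At $\|W\|$-almost every point, some $\pi_P$ has tangential Jacobian at least $c'(n)>0$. All its singular values on the tangent plane are then at least $c'$. On the set where this holds, preimages of null sets of $P$ are $\|W\|$-null. Fatou's lemma gives $\delta W(Z^\epsilon)\geq c''(n)A$ for small $\epsilon$.

The flow $\psi_t$ of $-Z^\epsilon$ is $1$-Lipschitz for $t\geq0$. Replacing $F$ by $\psi_t\circ F$ changes the functional by at most $t(cC-c''/k)A^{1/k}+o(t)$. This is negative when $c$ is small, a contradiction.
\end{proof}

For $S\in\Z$ write $G_s(S)=G_{w,s}(S)$, and let
\[
H_s(S)=\M_w(S)-\inf\{\M_w(f_{Y\#}S):\ Y\text{ admissible},\ \|Y\|_{C^1}\leq c_0,\ |Y|\leq s\}.
\]
For small constants $\theta,\rho_0>0$, let $K(S)$ be the union of $\B$ and the set of points $x$ such that
\[
\|S\|(\overline B_\rho(x))\geq\theta\rho^k\quad\text{for all }0<\rho<\min\{\rho_0,\dist(x,\B)\}.
\]
The set $K(S)$ is closed.

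\begin{lemma}\label{hair}
There are $\theta$, $\rho_0$ and $C$, independent of $S$ and $s$, such that:
\begin{enumerate}
\item[(a)] if $U$ is a finite union of disjoint balls in $M\setminus\B$ of radii less than $\rho_0$, and $Y$ is supported in the concentric balls of half the radii, with $\|Y\|_{C^1}\leq1$, then
\[
\delta_wS(Y)^2\leq C\big(G_s(S)+H_s(S)\big)\|S\|(U);
\]
\item[(b)] $\|S\|(M\setminus K(S))\leq C(G_s(S)+H_s(S))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $Y'$ be zero in the balls of radius at most $s$, and the mollification of $Y$ at scale $s/10$ in the others. Both $Y'$ and $Y''=Y-Y'$ are supported in $U$. We have $\|Y'\|_s+\|Y''\|_{C^1}\leq C$ and $|Y''|\leq Cs$. Apply the definition of $G_s$ to $Y'$, and \eqref{taylor} and \eqref{gain} to $Y''$.

(b) Almost every $x\notin K(S)$ has density one. Start from a radius at which the defining inequality fails, and divide it by $8$ repeatedly. We find $\rho$ such that
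\[
m:=\|S\|(\overline B_\rho(x))<\theta\rho^k\leq8^k\|S\|(\overline B_{\rho/8}(x)).
\]
Apply Lemma \ref{collapse} to the part of $S$ in $\overline B_\rho(x)$. The tangential derivative of $F$ has norm at most $1$ and rank at most $k-1$, so $\dv_P(F-\id)\leq-1$ almost everywhere. Let $\chi$ be a cutoff with compact support in $B_{\rho/2}(x)$, equal to $1$ on $B_{\rho/4}(x)$. Then $Y_x=\chi(F-\id)$ has Lipschitz constant at most $C$, and
\[
\delta_wS(Y_x)\leq-w(x)8^{-k}m+C(\theta^{1/k}+\rho_0)m\leq-cm .
\]
Tangential derivatives converge weakly under mollification, so we may take $Y_x$ smooth. By Besicovitch's theorem, finitely many of these balls are disjoint and have a union $U$ with $\|S\|(U)\geq c\|S\|(M\setminus K(S))$. Apply (a) to the sum of the corresponding fields.
\end{proof}

We also need a form of Allard's strong constancy lemma \cite{al3}. We recall its proof.

\begin{lemma}\label{constancy}
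Let $E_j$ be $k$-rectifiable sets with $|E_j|\rightarrow\vartheta|P|$ in $B_2\subset\R^n$, where $P$ is a $k$-plane through $0$. Suppose that $\delta|E_j|\rightarrow0$ in the norm dual to $C^1_c(B_2)$. For $y$ in the unit disk $D\subset P$, let $N_j(y)$ be the number of points $x\in E_j$ with $\pi_Px=y$ and $|x-y|<1$. Then $N_j\rightarrow\vartheta$ in measure. In particular, $\vartheta$ is an integer.
\end{lemma}

\begin{proof}
Test with fields $Z\circ\pi_P$, cut off away from $P$. Varifold convergence gives $|\int N_j\dv Z|\leq o(1)\sup|DZ|$ for $Z\in C^1_c(D;P)$. By the Hahn--Banach theorem, $DN_j=\dv A_j$ for matrix valued measures $A_j$ with mass tending to zero. We may mollify, changing $N_j$ by $o(1)$ in $L^1_{loc}$. For $\chi\in C_c^\infty(D)$,
\[
\chi N_j=\Delta^{-1}\dv\dv(\chi A_j)+\Delta^{-1}\dv(N_jD\chi-A_jD\chi).
\]
The first term tends to zero in distributions, and in measure by the weak $L^1$ estimate for singular integrals. The second is precompact in $L^1_{loc}$, and so converges there to $\chi\vartheta$.
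\end{proof}

We will use the following consequence. Suppose that chains converge as varifolds to a rectifiable varifold $W$, and that their first variations tend to zero in the norm dual to $C^1_c$. Then $W$ is integral. To see this, blow up sufficiently slowly at a point where $W$ has a tangent plane. The contributions of the metric and the weight disappear in the blow-up.

\subsection{Weights vanishing on a closed set}
For each $i\geq1$, fix a finite smooth partition of unity $\{\chi_{il}\}_l$ whose supports have diameter at most $2^{-i}$ and bounded overlap, with $\|\chi_{il}\|_{C^q}\leq C2^{iq}$. For a closed set $K$ let
\[
\varphi_K=\sum\big\{2^{-iq}\chi_{il}:\ \dist(\spt\chi_{il},K)>2^{-i}\big\}.
\]
Near a point $x$, the sum over $l$ is zero if $2^{-i}\geq\dist(x,K)$, and it is constant if $2^{-i}<\dist(x,K)/2$. So the partial sums in $i$ are uniformly bounded in $C^q$, and $w+\varepsilon\varphi_K\in\U$ for all $K$ when $\varepsilon$ is small. Furthermore:
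\begin{itemize}
\item $\varphi_K=0$ on $K$, and $\varphi_K\geq c\dist(\cdot,K)^q$ if $K\neq\varnothing$;
\item if $K\subset K'$, then $\varphi_{K'}\leq\varphi_K$;
\item if all limit points of the sets $K_j$ lie in $K$, then $\varphi_K\leq\varphi_{K_j}+o(1)$ uniformly.
\end{itemize}

Given $S$ and $s$, choose a competitor $S^\flat=f_{Y\#}S$ in the definition of $H_s$ with $\M_w(S^\flat)\leq\M_w(S)-H_s(S)/2$. If $\M_w(S)<b$, then $\Flat(S,S^\flat)\leq Cs$. By Lemma \ref{hair}(b), $\int\varphi_{K(S)}\,d\|S^\flat\|\leq C(G_s(S)+H_s(S)+s)$. We now fix $\varepsilon>0$, independent of $S$ and $s$, so small that $w+\varepsilon\varphi_K\in\U$ for all $K$ and
\begin{equation}\label{flat}
\M_{w+\varepsilon\varphi_{K(S)}}(S^\flat)\leq\M_w(S)+\frac{c_1}2G_s(S)-\frac14H_s(S)+Cs .
\end{equation}

\subsection{The localization theorem}
This is the only step which uses the hypothesis on lower degrees. The proof is an acyclic carrier argument.

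\begin{thm}\label{local}
There is an integral varifold $V$, stationary for $w$ and supported in $M_0$, with $\M_w(V)=\LL$ and the following property. Put
\[
K=\B\cup\spt\|V\|,\qquad u=w+\varepsilon\varphi_K .
\]
Then there is a sweepout with $\M_u(\Phi_j)\leq\LL+o(1)$ on $X_j$ and $\M_u(\Phi_j)\leq a_0+o(1)$ on $\partial X_j$.
\end{thm}

\begin{proof}
Let $\kappa>0$ be small. Choose a sweepout below $\LL+\kappa$ whose boundary lies below some $a_1\in(a_0,a)$. Choose $\eta>0$ with $(d+4)\eta<\min\{\kappa,a-a_1\}$. Lemma \ref{open}(b), with $J=[a_0,b]$, gives numbers $\delta^{(0)}\leq\dots\leq\delta^{(d)}=\kappa$ such that its conclusion holds in degree $j<d$ with $\delta=\delta^{(j)}$ and $\delta'=\delta^{(j+1)}$.

Take $s$ much smaller than $\eta$ and $\delta^{(0)}$. Proposition \ref{tight} gives a family $\Psi:X\rightarrow\Z$ with $\xi(\Psi)=1$. After subdividing $X$, the chains $S_v=\Psi(v)$ at the vertices of any simplex are within $\delta^{(0)}/2$ of each other for $\F$. Moreover,
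\begin{equation}\label{top}
\M_w(S_v)+c_1G_s(S_v)\leq\LL+\kappa+\eta ,
\end{equation}
with $a_1+\eta$ on the right if $v\in\partial X$. Let $c_v$ be the left side of \eqref{flat} for $S=S_v$. Then
\begin{equation}\label{cv}
c_v\leq\LL+\kappa+2\eta-\frac{c_1}2G_s(S_v)-\frac14H_s(S_v),
\end{equation}
and $c_v\leq a_1+2\eta$ on $\partial X$. For a simplex $\tau$ of $X$, put
\[
K_\tau=\bigcup_{v\in\tau}K(S_v),\qquad w_\tau=w+\varepsilon\varphi_{K_\tau},\qquad c_\tau=\eta+\max_{v\in\tau}\max\{a_0,c_v\},
\]
and consider the pairs
\[
(\mathcal R^j_\tau,\mathcal S^j_\tau)=\big(R_{w_\tau}(c_\tau+j\eta,\delta^{(j)}),\,R_{w_\tau}(a_0+j\eta,\delta^{(j)})\big),\qquad 0\leq j\leq d.
\]
They increase with $\tau$ and with $j$. For $j<d$, the inclusion of the $j$-th pair in the next one vanishes on $H_j$. The vertex map $v\mapsto S_v^\flat$ induces a chain map $\phi$ with $\phi\tau$ in $\mathcal R^0_\tau$.

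By induction on $j<d$, we assign to each $j$-simplex $\tau$ a $(j+1)$-chain $D\tau$ in $\mathcal R^{j+1}_\tau$ such that
\[
p\tau:=\partial D\tau+\phi\tau+D\partial\tau\quad\text{lies in }\mathcal S^{j+1}_\tau .
\]
Indeed, the chain $y_\tau=\phi\tau+D\partial\tau$ lies in $\mathcal R^j_\tau$, and $\partial y_\tau=p\,\partial\tau$ lies in $\mathcal S^j_\tau$. Hence $y_\tau$ is a relative boundary in the next pair, which gives $D\tau$.

For a $d$-simplex $\sigma$, the same formula defines a relative cycle $y_\sigma$ of $(\mathcal R^d_\sigma,\mathcal S^d_\sigma)$. We have $\sum_\sigma y_\sigma=\phi[X]+D\partial[X]$, and the last term lies in $R_w(a,\delta_0)$. Since $\xi(\phi[X])=1$, there is $\sigma$ with $\xi(y_\sigma)=1$.

Now let $\kappa\rightarrow0$ along a sequence. The cycles $y_\sigma$ give a sweepout, so $\liminf c_\sigma\geq\LL>a_0$. By \eqref{flat}, \eqref{top} and \eqref{cv}, some vertex $v$ of $\sigma$ satisfies
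\[
G_s(S_v)+H_s(S_v)\rightarrow0,\qquad\M_w(S_v)\rightarrow\LL .
\]
Along a subsequence, $|S_v|$ converges to a stationary varifold $V$ supported in $M_0$. By Lemma \ref{hair}(b), each point of $\spt\|V\|$ is a limit of points of $K(S_v)$. So $V$ has positive density on $\spt\|V\|\setminus\B$, and it is rectifiable. It is integral by Lemmas \ref{hair}(a) and \ref{constancy}, together with \eqref{nomass}.

The chains at the other vertices of $\sigma$ also converge to $V$ as varifolds. By the lower density bound, all limit points of the sets $K_\sigma$ lie in $K$. Therefore $u\leq w_\sigma+o(1)$, and the cycles $y_\sigma$ give the required sweepout.
\end{proof}

From now on $V$, $K$ and $u$ are those of Theorem \ref{local}.

\section{Almost minimizing slices}\label{s-am}

We run the combinatorial argument of Pitts \cite{pitts} at a single scale $r$, and keep track of its cost.

\begin{defi}
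A chain $S\in\Z$ is \emph{improvable at $y$ at scale $r$} if there is an $\Flat$-continuous path $\{S_t\}_{0\leq t\leq1}$ in $\Z$ with $S_0=S$, $\spt(S_t+S)\subset\overline B_r(y)$, and
\[
\M_w(S_t)\leq\M_w(S)+r^k,\qquad\M_w(S_1)\leq\M_w(S)-r^{k+1}.
\]
\end{defi}

\begin{prop}\label{am}
For every small $r>0$ there is $S_r\in\Z$, supported in $M_0$, such that the following hold with $C$ independent of $r$:
\begin{enumerate}
\item[(1)] $|\M_w(S_r)-\LL|\leq Cr^k$;
\item[(2)] $\int\dist(\cdot,K)^q\,d\|S_r\|\leq Cr^k$;
\item[(3)] $G_{u,r}(S_r)\leq Cr^k$;
\item[(4)] the set $\I_r$ of points at which $S_r$ is improvable at scale $r$ is covered by $C/r$ balls of radius $10r$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $r$. Apply Proposition \ref{tight}, with $s=r$, to the sweepout of Theorem \ref{local}. We obtain a sweepout $\{\Phi_j\}$, with fineness for $\F$ tending to zero, such that
\[
\M_w(\Phi_j)+\varepsilon\int\varphi_K\,d\|\Phi_j\|+c_1G_{u,r}(\Phi_j)\leq\LL+o(1),
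\]
and $\M_w(\Phi_j)\leq a_0+o(1)$ on $\partial X_j$. Call a slice $S$ \emph{high} if $\M_w(S)\geq\LL-(d+2)r^k$. For large $j$, every high slice satisfies (1)--(3). Let $N=\lceil(d+2)/r\rceil$. We are done unless, for all large $j$, every high slice is improvable at $2^{d+1}N$ points with mutual distances at least $10r$. Suppose that this is the case.

Subdivide $X_j$ so that the image of each simplex has $\F$-diameter $o(1)$. For each simplex $\tau$, let $S_\tau$ be the slice at one of its vertices. We proceed by increasing dimension. If $S_\tau$ is high, choose $N$ of its separated points at distance at least $5r$ from all points chosen for the proper faces of $\tau$. This is possible, because each of those points excludes at most one candidate.

Perform the $N$ improvements one after another. This gives a continuous path of cycles $R_\tau(t)$, supported in the chosen balls, with $R_\tau(0)=0$ and
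\begin{align*}
\M_w(S_\tau+R_\tau(t))&\leq\M_w(S_\tau)+r^k,\\
\M_w(S_\tau+R_\tau(1))&\leq\M_w(S_\tau)-(d+2)r^k .
\end{align*}
If $S_\tau$ is not high, let $R_\tau=0$. In both cases $\M_w(S_\tau+R_\tau(1))\leq\LL-(d+2)r^k+o(1)$.

Let $\lambda_\tau(x)$ be the coordinates of $x$ in the barycentric subdivision. The simplices with $\lambda_\tau(x)>0$ form a flag. Their chosen points are $5r$-separated, and there are at most $(d+1)N$ of them. By Lemma \ref{glue}(a) and compactness, there is a chain $S(x)$ with $\F(S(x),\Phi_j(x))=o(1)$ which agrees with $S_\tau$ on the balls of $\tau$, for each $\tau$ in the flag. Define
\[
\Psi_j(x)=S(x)+\sum_\tau R_\tau\big(\min\{1,(d+1)\lambda_\tau(x)\}\big).
\]
The sum is continuous in $x$, so the fineness of $\Psi_j$ tends to zero. At most $d+1$ of the parameters are nonzero, and one of them equals $1$. Hence
\[
\M_w(\Psi_j)\leq\LL-r^k+o(1)\ \text{ on }X_j,\qquad\M_w(\Psi_j)\leq a_0+(d+1)r^k+o(1)\ \text{ on }\partial X_j .
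\]
The part of $R_\tau(t)$ in one ball is a cycle of mass at most $C(\|S_\tau\|(\overline B_r(y))+r^k)$. Filling these cycles by cones gives $\Flat(\Psi_j,\Phi_j)\leq Cr+o(1)$. So, for small $r$, $\xi(\Psi_j)=1$ and $\{\Psi_j\}$ is a sweepout. This contradicts the definition of $\LL$.
\end{proof}

\section{Regularity and proof of Theorem \ref{thmC}}\label{s-reg}

Property (2) says that $S_r$ lies near $V$. We must show that, conversely, $S_r$ accounts for all of $V$ at scale $r$ around most points.

Fix a compact set $\Omega\subset M\setminus\B$, a compact neighborhood $\Omega'\subset M\setminus\B$ of it, and $0<\beta<1/k$. Constants may depend on these choices. Fix also a small radius $\rho_1$, and a smooth nonincreasing function $\zeta$ with $\zeta=1$ on $[0,3/4]$ and $\zeta=0$ on $[1,\infty)$. By monotonicity, $\|V\|(B_\rho(x))$ is comparable to $\rho^k$ for $x\in\Omega'\cap\spt\|V\|$ and small $\rho$.

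\begin{lemma}\label{upper}
$\|S_r\|(B_\rho(x))\leq C\rho^k$ for $x\in\Omega'$ and $\rho\geq r$.
\end{lemma}

\begin{proof}
Let $\Theta$ be the supremum of $\rho^{-k}\|S_r\|(B_\rho(x))$ over $r\leq\rho\leq\rho_1$. Put $t=\dist(x,\cdot)$ and $m(\rho)=\rho^{-k}\int\zeta(t/\rho)\,d\|S_r\|$. The field $Y=\zeta(t/\rho)\,t\nabla t$ has $\|Y\|_r\leq C$. So (3) gives
\[
-m'(\rho)\leq C\Theta+C\rho^{-1}(r/\rho)^{k/2}\Theta^{1/2}.
\]
Integrating, we get $\Theta\leq C\rho_1^{-k}+C\rho_1\Theta+C\Theta^{1/2}$, with $C$ independent of $\rho_1$. This bounds $\Theta$, since $\rho_1$ is small.
\end{proof}

Define the bad set and the bad measure by
\[
N_r=\{\dist(\cdot,K)>r^{1+\beta}\}\cup\{\dist(\cdot,\I_r)<r^{1-\beta}\},\qquad\nu_r=\|S_r\|\llcorner(N_r\cap\Omega').
\]
By (2), (4) and Lemma \ref{upper},
\begin{equation}\label{nu}
\nu_r(M)\leq Cr^{k-q(1+\beta)}+Cr^{k(1-\beta)-1}\leq Cr^{k-q-k\beta}\rightarrow0 .
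\end{equation}
Let $y\in\Omega'\setminus\I_r$, and let $Y$ be supported in $B_r(y)$ with $\|Y\|_{C^1}\leq1$. The path $f_{tY\#}S_r$ is not an improvement. So \eqref{taylor}, \eqref{gain} and Lemma \ref{upper} give
\begin{equation}\label{fine}
|\delta_wS_r(Y)|\leq Cr^{k+1/2}.
\end{equation}

\begin{lemma}\label{scale-r}
Let $r_j\rightarrow0$ and $y_j\in\Omega'$, with $\dist(y_j,\I_{r_j})/r_j\rightarrow\infty$. Blow up $S_{r_j}$ at $y_j$ by the factor $1/r_j$. Every varifold limit is of the form $|T_\infty|$, where $T_\infty$ is a cycle mod $2$ in $\R^n$ which minimizes mass in all balls of a fixed radius.
\end{lemma}

\begin{proof}
Let $W$ be a varifold limit and $T_\infty$ a corresponding flat limit. We use the preceding estimates on a neighborhood of $\Omega'$. By \eqref{fine}, $W$ is stationary. By Lemma \ref{upper} and monotonicity, $\|W\|(B_\rho(z))\leq C\rho^k$ for all $z$ and $\rho$.

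Let $\lambda$ be small. Let $T'$ be a cycle which agrees with $T_\infty$ outside $B_\lambda(z)$ and has no more mass there. By slicing, for almost every $\lambda'\in(\lambda,2\lambda)$ and along a subsequence, there are cycles $R_j$ in $\overline B_{\lambda'}(z)$ whose addition replaces the rescaled $S_{r_j}$ by $T'$ in that ball, up to mass $o(1)$. Their masses are at most $C\lambda^k$.

Add to $S_{r_j}$ the dilations of $R_j$ about $z$ with ratio $t\in[0,1]$. If $\lambda$ is small, this path raises $\M_w$ by less than $r_j^k$. It is not an improvement, so $\|W\|(B_{\lambda'}(z))\leq\|T'\|(B_{\lambda'}(z))$. Since $\|T_\infty\|\leq\|W\|$, the cycle $T_\infty$ is minimizing. The choice $T'=T_\infty$ gives $W=|T_\infty|$.
\end{proof}

\begin{lemma}\label{dominate}
For every $\kappa>0$ there is $C_\kappa$ such that the following holds for small $r$. If $x\in\Omega$, $r\leq\rho\leq\rho_1$, and $f:M\rightarrow[0,1]$ is supported in $B_{2\rho}(x)$ with Lipschitz constant at most $1/r$, then
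\begin{equation}\label{dom}
\int f\,d\|S_r\|\leq\int f\,d\|V\|+\kappa\rho^k+C_\kappa\nu_r(B_{5\rho}(x)).
\end{equation}
Moreover, $\|S_r\|\rightarrow\|V\|$ as $r\rightarrow0$.
\end{lemma}

\begin{proof}
We use a partition of unity at scale $r$ with bounded overlap. After changing $\kappa$, it suffices to prove
\[
\int f\,d\|S_r\|\leq\int f\,d\|V\|+\kappa\|V\|(B_{3r}(y))+C_\kappa\nu_r(B_r(y))
\]
when $f$ is supported in $B_r(y)\subset\Omega'$ and has Lipschitz constant at most $C/r$. This is trivial if $B_r(y)\subset N_r$. Otherwise $\|V\|(B_{3r}(y))\geq cr^k$ and $\dist(y,\I_r)\geq r^{1-\beta}-r$.

Suppose that the inequality fails along $r_j\rightarrow0$ with $C_\kappa=j$. Then $\nu_{r_j}(B_{r_j}(y_j))=o(r_j^k)$. Blow up. The chains converge to $|T_\infty|$ as in Lemma \ref{scale-r}. The varifold $V$ converges, together with its support, to a stationary integral varifold $V_\infty$. By the definition of $N_r$, the measure $\|T_\infty\|\llcorner B_1$ is concentrated on $\spt\|V_\infty\|$. Since $T_\infty$ has multiplicity one,
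\[
\|T_\infty\|\leq\HH^k\llcorner\spt\|V_\infty\|\leq\|V_\infty\|\quad\text{in }B_1 .
\]
The rescaled functions $f$ subconverge uniformly, and we reach a contradiction. This proves \eqref{dom}.

Let $V'$ be a limit of $|S_r|$. It is supported in $M_0$ and stationary for $u$ by (3), so $\|V'\|(\B)=0$. Since $\Omega$ is arbitrary, \eqref{nu} and \eqref{dom} give $\|V'\|\leq\|V\|$. By (1), $\M_w(V')=\LL=\M_w(V)$. Hence $\|V'\|=\|V\|$.
\end{proof}

\begin{lemma}\label{intermediate}
Suppose that $x_j\in\Omega$, $\rho_j\rightarrow0$, $\rho_j/r_j\rightarrow\infty$, and $\nu_{r_j}(B_{5\rho_j}(x_j))=o(\rho_j^k)$. Blow up $S_{r_j}$ and $V$ at $x_j$ by the factor $1/\rho_j$, and let $W$ and $V_\infty$ be subsequential limits. Then the first variations of the rescaled chains tend to zero in the norm dual to $C_c^1(B_2)$, and $V_\infty-W$ is a stationary integral varifold in $B_2$.
\end{lemma}

\begin{proof}
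We omit the index $j$. Let $Y$ be supported in $B_{2\rho}(x)$ with $\|Y\|_{C^1}\leq1$, and let $Y'$ be its mollification at scale $r$. By (3), $|\delta_uS_r(Y')|\leq C(r\rho)^{k/2}$.

Since $|Y-Y'|\leq Cr$, a partition of unity at scale $r$ splits $Y-Y'$ into fields of bounded $C^1$ norm. The balls contained in $N_r$ contribute at most $C\nu_r(B_{5\rho}(x))$ to $\delta_wS_r(Y-Y')$. The other balls are centered within $2r$ of $\spt\|V\|$, so there are at most $C(\rho/r)^k$ of them. By \eqref{fine}, they contribute at most $Cr^{1/2}\rho^k$. All these terms are $o(\rho^k)$, as are the errors due to the weights and the metric. This proves the first claim.

In particular, $W$ is stationary in $B_2$. By \eqref{dom}, $\|W\|\leq\|V_\infty\|$ there. So $W$ has positive density almost everywhere, and it is rectifiable. It is integral by Lemma \ref{constancy}, and the second claim follows.
\end{proof}

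The density gap for integral varifolds now prevents errors from accumulating over many scales. Let $\kappa_0=4^{-k}\omega_k/2$, where $\omega_k$ is the volume of the unit $k$-ball. By monotonicity,
\begin{equation}\label{gap}
\|W\|(B_{3R/4})\leq\kappa_0R^k\quad\Longrightarrow\quad\|W\|(B_{R/2})=0
\end{equation}
for every stationary integral varifold $W$ in $B_R\subset\R^n$. Put
\[
\Delta_r(x,\rho)=\rho^{-k}\int\zeta\big(\dist(x,\cdot)/\rho\big)\,d\big(\|V\|-\|S_r\|\big).
\]

\begin{lemma}\label{propagate}
There is $\sigma\in(0,\rho_1)$ with the following property. If $x\in\Omega$, $r/\sigma\leq\rho\leq\sigma$, $\nu_r(B_{5\rho}(x))\leq\sigma\rho^k$ and $\Delta_r(x,\rho)\leq\kappa_0$, then $\Delta_r(x,\rho/2)\leq\kappa_0$.
\end{lemma}

\begin{proof}
A sequence of counterexamples with $\sigma\rightarrow0$ satisfies the hypotheses of Lemma \ref{intermediate}. By \eqref{gap}, $V_\infty-W$ vanishes in $B_{1/2}$. So $\Delta_r(x,\rho/2)\rightarrow0$ along a subsequence, a contradiction.
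\end{proof}

\begin{prop}\label{cones}
Outside a set of Hausdorff dimension at most $q$, every tangent cone of $V$ at a point of $\spt\|V\|\setminus\B$ is the multiplicity one varifold of a mass minimizing cycle mod $2$.
\end{prop}

\begin{proof}
Let $A_r$ be the set of $x\in\Omega\cap\spt\|V\|$ such that $\nu_r(B_{5\rho}(x))>r^\beta\rho^k$ for some $\rho\in[r,\rho_1]$. By Vitali's lemma, $A_r$ is covered by balls of radii $25\rho_i$ with $\rho_i\geq r$ and $\sum\rho_i^k\leq r^{-\beta}\nu_r(M)$. The part of $\spt\|V\|$ in each of them is covered by $C(\rho_i/r)^k$ balls of radius $r$. By \eqref{nu}, $A_r$ is covered by $Cr^{-q-(k+1)\beta}$ balls of radius $r$. Therefore the set of points which lie in $A_r$ for infinitely many dyadic $r$ has dimension at most $q+(k+1)\beta$.

Let $x\in\Omega\cap\spt\|V\|$ lie outside this set. Fix a dyadic $\rho_2\leq\sigma$. By Lemma \ref{dominate}, $\Delta_r(x,\rho_2)\rightarrow0$. For small dyadic $r$, we can iterate Lemma \ref{propagate} and obtain
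\begin{equation}\label{allscales}
\Delta_r(x,\rho)\leq\kappa_0\quad\text{for all dyadic }\rho\in[r/\sigma,\rho_2].
\end{equation}

Let $V_\infty$ be a tangent cone at $x$. Being a cone, it arises along a sequence of dyadic scales $r_j$. Let $W$ be a limit of the blow-ups of $S_{r_j}$ at $x$ by the factor $1/r_j$. Since $x\notin A_{r_j}$, the rescaled measures $\nu_{r_j}$ tend to zero. So \eqref{dom} gives $\|W\|\leq\|V_\infty\|$ in $\R^n$.

If $\dist(x,\I_{r_j})\leq r_j^{1-\beta}/2$ for infinitely many $j$, then $W=0$. Otherwise Lemma \ref{scale-r} applies. In either case $V_\infty-W$ is a stationary integral varifold. By \eqref{allscales} and \eqref{gap}, it vanishes. As $V_\infty\neq0$, the second case holds and $V_\infty=|T_\infty|$. By homogeneity, $T_\infty$ is minimizing in every ball. Finally, let $\beta\rightarrow0$ and let $\Omega$ exhaust $M\setminus\B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
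Almgren's stratification theorem \cite{alm3,wh2} says that, outside a set of dimension at most $k-2$, each point of $\spt\|V\|\setminus\B$ has a tangent cone invariant along a $(k-1)$-dimensional subspace. Such a cone is a union of half-planes with a common edge.

Suppose that the point is also not exceptional in Proposition \ref{cones}. Then the half-planes have multiplicity one and are even in number. Any two of them are opposite, since otherwise cutting the corner between them would lower the mass. So the cone is a plane of multiplicity one, and the point is regular by Allard's theorem. Thus $V$ is an embedded minimal submanifold of multiplicity one, outside $\gamma$ and a relatively closed set of dimension at most $\max\{k-2,q\}$.

Let $T\in\Z$ be a flat limit of a sequence $S_{r_j}$. Then $\|T\|\leq\|V\|$. Near a regular point $x$ of multiplicity one, the constancy theorem shows that $T$ is either zero or the whole sheet. Blow up $S_{r_j}$ at $x$ sufficiently slowly. By \eqref{nu}, Lemma \ref{intermediate} applies, and then Lemma \ref{constancy} applies with $\vartheta=1$. The mod $2$ projections of the rescaled chains therefore converge to the whole disk, so $T$ is not zero near $x$. Hence $V=|T|$, and $T$ is an almost regular minimal submanifold with $\M_w(T)=\LL$.
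\end{proof}

\section{Proofs of Theorems \ref{thmA} and \ref{thmB}}\label{s-main}

\subsection{Generic metrics}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $d_I(w)\in\{0,1,\dots,\infty\}$ be the least degree in which $I$ is essential. By Lemma \ref{open}(a), the sets $\{d_I\leq j\}$ are open. In any nonempty open set of weights, the subset where $d_I$ takes its least value is therefore open and nonempty. So the set $\mathcal O_I$ of weights near which $d_I$ is constant is open and dense.

If $w\in\mathcal O_I$ and $I$ meets $\Lambda(w)$, then $d_I(w)<\infty$ and Theorem \ref{thmC} applies. The residual set is the intersection of the $\mathcal O_I$ over intervals with rational endpoints.

The same argument works in the space of smooth metrics with the $C^q$ topology. We apply Theorem \ref{thmC} with the given metric as background and $w=1$. Its hypothesis holds for nearby smooth weights, and hence for all nearby weights by Lemma \ref{open}(a).
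\end{proof}

We record that the spectrum contains the usual cohomological widths in their discrete form; compare \cite{alm1,guth}.

\begin{prop}\label{widths}
If $M$ is closed and $\Z$ is the class of boundaries, then $\Lambda(w)$ is unbounded.
\end{prop}

\begin{proof}
Let $m=n-k$ and let $\delta_1$ be small. Almgren's construction \cite{alm1} uses isoperimetric fillings to assign a small $(k+j)$-chain to each $j$-simplex of $R_w(\infty,\delta_1)$, for $1\leq j\leq m+1$. It sends $m$-cycles to $H_n(M;\mathbb Z_2)$, and so defines $\lambda\in H^m(R_w(\infty,\delta_1);\mathbb Z_2)$. Let $\ell_p$ be the infimum of the numbers $c$ such that $\lambda^p\neq0$ on $R_w(c,\delta)$ for all $\delta\leq\delta_1$.

The fibers of a generic piecewise linear map $M\rightarrow\R^m$ form a continuous map $S^m\rightarrow\Z$ of bounded mass on which $\lambda\neq0$. Extend it linearly to the free $\mathbb Z_2$-module on the pointed sphere, which is a $K(\mathbb Z_2,m)$ by \cite{DT}. There $\lambda$ becomes the fundamental class, and each power of that class is nonzero on a finite subcomplex. So $\ell_p<\infty$.

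For small $c$, the set $\{\M_w<c\}$ has diameter less than $\delta_1$, so $\ell_p>0$. As in Lemma \ref{xi}, the inclusion of $R_w(c,\delta_1/3)$ factors up to homotopy through a finite complex, so $\ell_p\rightarrow\infty$. Finally, let $a_0<a<\ell_p<b_0<b$, and choose $\delta_0$ such that $\lambda^p=0$ on $R_w(a,\delta_0)$. A cycle of $R_w(b_0,\delta)$ detected by $\lambda^p$ is nonzero in $H^w_{pm}(b,a;\delta_0)$. Thus $\ell_p\in\Lambda(w)$.
\end{proof}

\subsection{The mountain pass}
The next lemma is the mod $2$ version of results of White \cite{wh1} and of Inauen and Marchese \cite{IM}. We follow the penalization argument of \cite{IM}.

\begin{lemma}\label{strict}
Each $\Gamma=\Gamma_i$ in Theorem \ref{thmB} is a strict local minimizer of $\M_w$ in $\Z$.
\end{lemma}

\begin{proof}
Let $T+\Gamma=\partial Q$. Slice by the small normal disks of $\Gamma$. For almost every $y\in\Gamma$, the slice $Q_y$ is a $1$-chain whose boundary in the open disk is $y+T_y$. If $\M(Q_y)$ is less than the radius of the disk, then $T_y$ has a point within distance $\M(Q_y)$ of $y$. The normal projection has Jacobian at most $1+C\dist(\cdot,\Gamma)$, and $\int_\Gamma\M(Q_y)\,dy\leq C\M(Q)$. The area formula gives
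\[
\M_w(T)\geq\M_w(\Gamma)-C_1\Flat(T,\Gamma)\quad\text{for all }T\in\Z .
\]

Suppose that $\M_w(T_j)\leq\M_w(\Gamma)$ and $0<\epsilon_j=\Flat(T_j,\Gamma)\rightarrow0$. Let $R_j$ minimize $\M_w(R)+2C_1|\Flat(R,\Gamma)-\epsilon_j|$. Comparison with $T_j$ gives $\M_w(R_j)\leq\M_w(\Gamma)$ and $2\epsilon_j/3\leq\Flat(R_j,\Gamma)\leq2\epsilon_j$. So $R_j\neq\Gamma$ and $|R_j|\rightarrow|\Gamma|$.

Also $\M_w(R_j)\leq\M_w(R)+2C_1\Flat(R,R_j)$ for all $R\in\Z$. Hence the $R_j$ have uniformly bounded mean curvature off $\B$, and uniform lower density bounds away from $\gamma$. By Allard's interior and boundary regularity theorems \cite{al1,al2}, they are normal graphs over $\Gamma$ of sections which vanish on $\gamma$ and tend to zero in $C^1$. Strict stability gives $\M_w(R_j)>\M_w(\Gamma)$, a contradiction.
\end{proof}

\begin{lemma}\label{paths}
Any two chains in $\Z$ are joined by a continuous path of bounded mass. Given $c<c'$, there is $\delta>0$ such that any two chains in $\{\M_w<c\}$ at distance less than $\delta$ are joined by a continuous path with $\sup\M_w<c'$.
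\end{lemma}

\begin{proof}
Slicing a filling, we write the sum of the two chains as a finite sum of cycles of finite mass in small coordinate balls or half-balls. Shrinking these by dilations proves the first claim.

For the second, by compactness it suffices to join $S_j$ to $T$ for large $j$ in a subsequence, when $S_j\rightarrow T$, $|S_j|\rightarrow W$ and $\M_w(S_j)<c$. Slice small fillings of $S_j+T$ along the boundaries of a generic finite cover by small balls. We obtain a partition $A_1,\dots,A_l$ of $M$ with $\|W\|$-null boundaries, and cycles $R_i$ in $\overline A_i$ with $\sum R_i=S_j+T$. Each $R_i$ equals $(S_j+T)\llcorner A_i$ up to mass $o(1)$.

Since $\|T\|\leq\|W\|$, the chains $T^i=S_j+R_1+\dots+R_i$ have $\M_w(T^i)\leq c+o(1)$. Join $T^i$ to $T^{i-1}$ by adding the dilations of $R_i$ with ratio $t\in[0,1]$. If the balls are small, the dilations increase $\M_w$ by a factor at most $1+\kappa$. Along this path,
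\[
\M_w\leq\M_w(T^{i-1})+2\M_w(T\llcorner A_i)+2\kappa c+o(1).
\]
This is less than $c'$ for a fine cover, because $\|T\|$ has no atoms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Lemma \ref{paths} gives $c_*<\infty$. By Lemma \ref{strict} and compactness, the infimum of $\M_w$ on a small $\Flat$-sphere around $\Gamma_i$ exceeds $\M_w(\Gamma_i)$. So $c_*>\max_i\M_w(\Gamma_i)$.

Suppose first that some interval $I\ni c_*$ is not $0$-essential for any weight near $w$. Choose $a_0<a<c_*<b$ in $I$, with $a_0>\max_i\M_w(\Gamma_i)$. Let $\mathcal A$ be the set of chains joined to $\Gamma_1$ by a path with $\sup\M_w<c_*$. By Lemma \ref{paths}, for every $c<c_*$ and small $\delta$, no edge of $R_w(c,\delta)$ joins $\mathcal A$ to its complement. Fix such a $\delta_0$ for $c=a$. For a relative $1$-cycle $z$, let $\xi(z)$ be the number mod $2$ of points of $\partial z$ in $\mathcal A$. This defines a linear map on $H^w_1(b,a;\delta_0)$.

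Paths from $\Gamma_1$ to $\Gamma_2$ give sweepouts, so $\LL(\xi)\leq c_*$. A cycle with $\xi(z)=1$ has an edge which joins $\mathcal A$ to its complement, so $\LL(\xi)\geq c_*$. By Sections \ref{s-int}--\ref{s-reg}, with $d=1$, we obtain (i).

Otherwise there are rational intervals $I_j\ni c_*$ shrinking to $c_*$, and weights $w_j\rightarrow w$, such that $I_j$ is $0$-essential for $w_j$. If $w$ lies in the residual set of Theorem \ref{thmA}, we can take $w_j=w$. By \eqref{essential}, some component of a complex $R_{w_j}(b,\delta_0)$ misses $\{\M_{w_j}<a\}$, where $a<b$ lie in $I_j$. By compactness, $\M_{w_j}$ attains its minimum on the vertices of this component, at a chain $T_j$. This is a local minimizer with $\M_{w_j}(T_j)\in I_j$.

The field $Y_0$ of Proposition \ref{tight} shows that $T_j$ avoids a fixed collar of $\partial M$. The chain $T_j$ is stationary and stable, and it minimizes $\M_{w_j}$ in small balls. By Federer's theorem \cite{fed}, its interior singular set has dimension at most $k-2$. A subsequence of $|T_j|$ converges to a stationary varifold $V$ with $\M_w(V)=c_*$. It is integral by Allard's compactness theorem and \eqref{nomass}. Since $w_j\rightarrow w$ in $C^2$, its second variation along every smooth admissible field is nonnegative. This is (ii).
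\end{proof}

\end{document}
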